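\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\Var{{\rm Var}}
\def\Tr{{\rm Tr}}
\def\HS{{\rm HS}}
\def\TV{d_{\rm TV}}
\def\ep{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Dimension-free Berry--Esseen bounds]{Entropy of smoothed Bernoulli convolutions \\
and dimension-free Berry--Esseen bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60F05, 60E15}
\keywords{Central limit theorem, Entropic CLT, Berry--Esseen bound, Convex sets}

\begin{abstract}
We show that the Berry--Esseen inequality for convex sets in $\R^d$ holds with
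an absolute constant, which answers a question of Bentkus. Under a fourth moment
condition, the worst-case error of the normal approximation is shown to be of
exact order $\min\{1,d/\sqrt n\}$. The proof rests on a dimension-free entropy
bound for Bernoulli sums smoothed by a Gaussian noise.
\end{abstract}

\maketitle

\section{Introduction}

Consider a sum $S=\xi_1+\dots+\xi_n$ of independent mean zero random vectors
in $\R^d$, normalized so that the covariance matrix of $S$ is the identity
$I_d$. The main example is
$$
Z_n=\frac{1}{\sqrt n}\,(X_1+\dots+X_n),
$$
where the $X_k$ are i.i.d. and isotropic (mean zero, covariance $I_d$).
The error in the central limit theorem (CLT) is classically measured by the
distance
\begin{equation}\label{dist}
\Delta(S,Z)=\sup_B\,|\P\{S\in B\}-\P\{Z\in B\}|,
\end{equation}
where $Z$ is standard normal and $B$ runs over all convex Borel sets in $\R^d$.
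The problem is to bound it, with the correct dependence on the dimension,
in terms of the Lyapunov coefficients
$$
L_s=\sum_{i=1}^n \E\,|\xi_i|^s .
$$

Below, $c$ and $C$ denote positive absolute constants, which may vary from
place to place. For $d=1$, the Berry--Esseen theorem gives
$\Delta(S,Z)\le CL_3$. Following the work of Bergstr\"om \cite{Ber},
Sazonov \cite{Sa}, Nagaev \cite{Nag}, Senatov \cite{Se}, G\"otze \cite{G} and
others on the multidimensional case, Bentkus \cite{Be1}, \cite{Be2} proved that
\begin{equation}\label{bentkus}
\Delta(S,Z)\le C\,d^{1/4}L_3
\end{equation}
(see \cite{Ra} for explicit constants). Here $d^{1/4}$ is the order of the
largest Gaussian perimeter of a convex set, as shown by Ball \cite{Ba} and
Nazarov \cite{Naz}. It was asked in \cite{Be1} whether this factor can be
reduced, or even removed. Our first result removes it.

\begin{theorem}\label{T1}
In every dimension,
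$$
\Delta(S,Z)\le C\,L_3 .
$$
In particular, $\Delta(Z_n,Z)\le C\,\E\,|X_1|^3/\sqrt n$.
\end{theorem}

In terms of the third moment this is optimal up to the constant
(cf. \cite{Nag} and Remark \ref{R-third}). However, since
$\E\,|X_1|^3\ge d^{3/2}$, the bound can tend to zero only if $d=o(n^{1/3})$.
Higher moments allow a faster growth of the dimension. Fang and Koike
\cite{F-K} showed that
\begin{equation}\label{fk}
\Delta(S,Z)\le C\,d^{1/4}\sqrt{L_4}\,\big(1+|\log L_4|\big).
\end{equation}
When $\E\,|X_1|^4=O(d^2)$, this covers the range $d=o(n^{2/5})$ up to
logarithms, which Zhai \cite{Z} had reached for $|X_1|=O(\sqrt d)$. The range
$d=o(\sqrt n)$ appears in the work of Portnoy \cite{P}, under additional
regularity assumptions on the distribution. Other recent studies of the role of
the dimension in the CLT include \cite{A-L}, \cite{C-D}, \cite{N-S-S-U}.
To our knowledge, \eqref{bentkus} and \eqref{fk} are the best previous general
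bounds for the class of all convex sets. Neither extra factor in \eqref{fk}
is needed.

\begin{theorem}\label{T2}
In every dimension,
$$
\Delta(S,Z)\le C\sqrt{L_4}.
$$
In particular, if $\E\,|X_1|^4\le Md^2$, then
$\Delta(Z_n,Z)\le C\sqrt{M}\,d/\sqrt n$. Conversely, for all $n,d\ge1$,
there is an isotropic $X_1$ with $\E\,|X_1|^4\le 4d^2$ such that
\begin{equation}\label{lower}
\Delta(Z_n,Z)\ge c\,\min\Big\{1,\frac{d}{\sqrt n}\Big\}.
\end{equation}
\end{theorem}

Thus, for a fixed $M\ge4$, the CLT for convex sets holds uniformly over this
class of distributions if and only if $d=o(\sqrt n)$. The moment hypothesis is
satisfied whenever the coordinates of $X_1$ have fourth moments at most $M$,
whatever the dependence between them. Both upper bounds follow from one
inequality, Theorem \ref{general}, which requires only second moments.

Our starting point is the paper of Bobkov and Marsiglietti \cite{B-M}. They
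showed that, after a suitable small noise is added, even discrete sums approach
the normal law in relative entropy, and they studied Bernoulli summands in
detail. They also noted \cite[Remark 4.4]{B-M} that one may then remove the
noise and recover a CLT for the original sums. Their estimates pass through the
$L^2$-distance between densities and depend on $d$. We carry out both steps,
smoothing and removal of the noise, with absolute constants.

For a random vector $Y$ with a density and a finite second moment, let $h(Y)$
be its differential entropy, and let $D(Y)=h(G)-h(Y)$, where $G$ is normal with
the same mean and covariance. This is the relative entropy of $Y$ with respect
to $G$. Throughout, $\ep_1,\ep_2,\dots$ are independent Bernoulli signs, equal
to $\pm1$ with probability $1/2$.

\begin{theorem}\label{T3}
Let $v_1,\dots,v_n\in\R^d$, and let $X$ be a centered normal vector with
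a non-degenerate covariance matrix $Q$, independent of the signs. Then
$$
D\Big(X+\sum_{i=1}^n\ep_iv_i\Big)\le\frac23\,\sum_{i=1}^n s_i^3,
\qquad
s_i=\Big\la\Big(Q+\sum_{j<i}v_jv_j^T\Big)^{-1}v_i,\,v_i\Big\ra .
$$
\end{theorem}

Let us indicate how this is used when $S=\sum\ep_iv_i$ and all $v_i$ have the
same length $r=\sqrt{d/n}$. With $Q=\sigma^2I_d$ and a suitable ordering of the
vectors, the bound is small once $\sigma$ is a large multiple of $d^{1/4}r$.
Such a noise has length about $\sigma\sqrt d$, which is too much to remove by
the triangle inequality. But the distance to a convex set is a convex Lipschitz
function. It therefore fluctuates only by $O(\sigma)$ under the noise, and its
mean can be compared with the mean produced by a small part of the sum $S$
itself. Removing the noise then costs only the measure of a shell of width
$O(\sigma)$, which is $O(d^{1/4}\sigma)=O(d/\sqrt n)$.

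Theorem \ref{T3} is proved in Section \ref{S2}. Section \ref{S3} contains the
facts on convex functions which serve to remove the noise, and the noise itself
is constructed in Section \ref{S4}. Bernoulli sums are treated in
Section \ref{S5} and general sums in Section \ref{S6}. Lower bounds are given
in Section \ref{S7}. Apart from standard inequalities, the only external result
we use is Nazarov's perimeter bound, stated in Section \ref{S3}.

We write $\|\cdot\|$ and $\|\cdot\|_\HS$ for the operator and Hilbert--Schmidt
norms. Symmetric matrices are compared as quadratic forms, and
$\la A,A'\ra=\Tr(AA')$. By $G_A$ we denote a centered normal vector with
covariance $A$, independent of the other variables, and by $\Phi$ the standard
normal distribution function. The distance $\Delta$ is defined by \eqref{dist}
for any two random vectors; it is invariant under invertible affine maps.
The supremum over all Borel sets is denoted by $\TV$.

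\section{Entropy of smoothed Bernoulli convolutions}\label{S2}

We add the signs one at a time, and bound each increment of the entropy from
below by means of a linear estimate of the new sign. This is the scheme of
successive decoding for Gaussian multiple-access channels (cf. \cite{V-G}).
The point is that the resulting bound matches the Gaussian increment up to
terms of the third order.

\begin{proof}[{\bf Proof of Theorem} \ref{T3}]
For $0\le i\le n$, put
$$
Y_i=X+\sum_{j\le i}\ep_jv_j,\qquad Q_i=Q+\sum_{j\le i}v_jv_j^T .
$$
For $1\le j\le i\le n$, let $x_{ij}=\la Q_i^{-1}v_i,v_j\ra$ and $r_i=x_{ii}$.
By the formulas for rank one perturbations,
\begin{equation}\label{rankone}
r_i=\frac{s_i}{1+s_i},\qquad \frac{\det Q_{i-1}}{\det Q_i}=1-r_i,\qquad
Q_{i-1}^{-1}-Q_i^{-1}=\frac{Q_i^{-1}v_iv_i^TQ_i^{-1}}{1-r_i}.
\end{equation}
Hence the Gaussian increments satisfy
\begin{equation}\label{ginc}
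h(G_{Q_i})-h(G_{Q_{i-1}})=-\frac12\log(1-r_i)
\le\frac{r_i}2+\frac{r_i^2}4+\frac{r_i^3}{6(1-r_i)}
\le\frac{r_i}2+\frac{r_i^2}4+\frac{s_i^3}{6}.
\end{equation}

On the other hand, $h(Y_{i-1})=h(Y_i\,|\,\ep_i)$. So $h(Y_i)-h(Y_{i-1})$ is
the mutual information between $\ep_i$ and $Y_i$, which equals
$\log2-H(\ep_i\,|\,Y_i)$, where $H$ is the Shannon entropy. Let
$T=\la Q_i^{-1}v_i,Y_i\ra$. Comparing the conditional law of $\ep_i$ given
$Y_i$ with the weights $e^{\pm T}/(2\cosh T)$, and using the non-negativity of
relative entropy, we get
$$
h(Y_i)-h(Y_{i-1})\ge\E\,\ep_iT-\E\log\cosh T .
$$
The variable $T$ is the sum of $\sum_{j\le i}x_{ij}\ep_j$ and an independent
centered normal variable, and
$$
\E\,\ep_iT=\E\,T^2=r_i,\qquad
\E\,T^4=3r_i^2-2\sum_{j\le i}x_{ij}^4,\qquad \E\,T^6\le15\,r_i^3 .
$$
For $u\ge0$ we have $\tanh u\ge u-u^3/3$, so that
$\tanh^2u\ge2u\tanh u-u^2\ge u^2-2u^4/3$. Integrating
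$(\log\cosh u)''=1-\tanh^2u$ twice gives
$$
\log\cosh u\le\frac{u^2}2-\frac{u^4}{12}+\frac{u^6}{45},\qquad u\in\R .
$$
Consequently,
$$
h(Y_i)-h(Y_{i-1})\ge\frac{r_i}2+\frac{r_i^2}4-\frac{r_i^3}3
-\frac16\sum_{j\le i}x_{ij}^4 .
$$
Subtract this from \eqref{ginc} and sum over $i$. Since $D(Y_0)=0$,
\begin{equation}\label{Dsum}
D(Y_n)\le\frac12\sum_is_i^3+\frac16\sum_i\sum_{j\le i}x_{ij}^4 .
\end{equation}

It remains to estimate the double sum. From $\sum_{j\le i}v_jv_j^T\le Q_i$ and
from the last identity in \eqref{rankone}, respectively,
$$
\sum_{j:\,j\le i}x_{ij}^2\le r_i\le s_i,\qquad
\sum_{i:\,i\ge j}x_{ij}^2\le
\sum_{i:\,i\ge j}\la(Q_{i-1}^{-1}-Q_i^{-1})v_j,v_j\ra\le s_j .
$$
Also, $x_{ij}^2\le r_i\la Q_i^{-1}v_j,v_j\ra\le s_is_j$ by Cauchy's
inequality. Therefore
$$
\sum_i\sum_{j\le i}x_{ij}^4\le
\frac12\sum_i\sum_{j\le i}x_{ij}^2\,(s_i^2+s_j^2)\le\sum_is_i^3,
$$
and \eqref{Dsum} yields the theorem.
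\end{proof}

We record two consequences of Pinsker's inequality, according to which
$2\TV^2$ does not exceed the relative entropy. First, if $Q\ge\frac14I_d$ and
$A=\sum v_iv_i^T$, then Theorem \ref{T3} gives
\begin{equation}\label{bignoise}
\TV\Big(G_Q+\sum_i\ep_iv_i,\ G_{Q+A}\Big)\le C\,\Big(\sum_i|v_i|^6\Big)^{1/2}.
\end{equation}
Second, the sum of the two relative entropies between $G_A$ and $G_{A'}$ equals
$\frac12\Tr\big((A-A')A^{-1}(A-A')A'^{-1}\big)$. Hence
\begin{equation}\label{twogauss}
\TV(G_A,G_{A'})\le C\,\|A-A'\|_\HS\qquad\text{if }\ A,A'\ge\tfrac18I_d .
\end{equation}

\section{General bounds for convex functions}\label{S3}

Given a positive definite matrix $\Sigma$, let $\mathcal F_\Sigma$ be the class
of all convex functions $F:\R^d\to\R$ such that
$$
|F(x)-F(y)|\le|\Sigma^{-1/2}(x-y)|,\qquad x,y\in\R^d .
$$
This class is invariant under translations of the argument.

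Nazarov's theorem \cite{Naz} asserts that, if $p$ is the density of a normal
law on $\R^d$ with covariance matrix $W^{-1}$, then for every convex set $B$
with non-empty interior,
\begin{equation}\label{nazarov}
\int_{\partial B}p\;d\mathcal H^{d-1}\le C\,\|W\|_\HS^{1/2},
\end{equation}
where $\mathcal H^{d-1}$ is the surface measure. We need it in the following
form.

\begin{lemma}\label{shell}
Let $B$ be convex, $\emptyset\ne B\ne\R^d$. There is $F\in\mathcal F_\Sigma$
with $\{F<0\}\subset B\subset\{F\le0\}$ such that, for all $x\in\R^d$ and
$A\ge\frac13I_d$, the random variable $F(x+G_A)$ has a density bounded by
$C\|\Sigma\|_\HS^{1/2}$.
\end{lemma}

\begin{proof}
Take the signed distance
$$
F(x)=\sup_{\la\Sigma\theta,\theta\ra=1}\ \inf_{y\in B}\ \la x-y,\theta\ra .
$$
Clearly $F\le0$ on $B$, while $F\ge0$ outside $B$ by the separation theorem.
Thus $F$ is a finite supremum of affine functions from $\mathcal F_\Sigma$
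(we discard those $\theta$ for which the infimum is $-\infty$), and so
$F\in\mathcal F_\Sigma$. The supremum is attained, by upper semicontinuity in
$\theta$. Hence $\widetilde F(y)=F(\Sigma^{1/2}y)$ has a subgradient of length
one at every point, and $|\nabla\widetilde F|=1$ almost everywhere.

Let $p$ be the density of $\Sigma^{-1/2}(x+G_A)$. By the coarea formula,
$F(x+G_A)$ has density $s\mapsto\int_{\{\widetilde F=s\}}p\,d\mathcal H^{d-1}$.
For $s>\inf\widetilde F$, the set $\{\widetilde F=s\}$ is the boundary of the
convex set $\{\widetilde F\le s\}$, whose interior is non-empty. It remains to
apply \eqref{nazarov} with $W=\Sigma^{1/2}A^{-1}\Sigma^{1/2}\le3\Sigma$.
\end{proof}

The next lemma turns a comparison of conditional means into a comparison of
distribution functions. It is essential that the error is a small multiple
of $q$.

\begin{lemma}\label{compare}
Let $U,V$ be square integrable random variables, and let $\bar U,\bar V$ be
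their conditional means with respect to some $\sigma$-algebra. Suppose that
$\bar V\le\bar U+1$ and that both conditional variances are at most $2$.
Suppose also that each of $U,V$ falls into any interval of length one with
probability at most $q$. Then, for all $x\in\R$ and $\ell\ge1$,
$$
\P\{U\le x\}\le\P\{V\le x+3\ell\}+\frac{80\,q}{\ell}.
$$
\end{lemma}

\begin{proof}
By Chebyshev's inequality, $|U-\bar U|\le2$ with conditional probability at
least $1/2$. Hence $\bar U$ falls into any interval of length one with
probability at most $10q$. Split the half-axis $(x+\ell,\infty)$ into such
intervals. Applying Chebyshev's inequality conditionally once more, we get
$$
\P\{U\le x,\ \bar U>x+\ell\}\le10q\sum_{k=0}^\infty\frac2{(\ell+k)^2}
\le\frac{40\,q}\ell .
$$
In the same way, $\P\{V>x+3\ell,\ \bar V\le x+2\ell\}\le40q/\ell$. Since
$\bar V\le\bar U+\ell$, these two events cover $\{U\le x,\ V>x+3\ell\}$.
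\end{proof}

Finally, we compare Bernoulli and Gaussian vectors. The upper bound in
\eqref{sandwich} and the variance bounds below are standard (for the latter,
cf. \cite{B-L-M}). In the opposite direction, a standard normal vector would
lose a factor $\sqrt{\log m}$. We avoid this by using a normal vector whose
coordinates have small variances.

\begin{lemma}\label{domination}
Let $f:\R^m\to\R$ be convex and $1$-Lipschitz, let $\ep=(\ep_1,\dots,\ep_m)$,
and put $a=\sqrt{2/\pi}$. If $0\le\Gamma\le I_m$ and $\Gamma_{ii}\le\frac12$
for all $i$, then
\begin{equation}\label{sandwich}
\E f(aG_\Gamma)-C\,\Big(\sum_i\Gamma_{ii}^3\Big)^{1/2}\le\E f(\ep)
\le\E f(a^{-1}G_{I_m}).
\end{equation}
Each of $f(aG_\Gamma)$, $f(\ep)$, $f(a^{-1}G_{I_m})$ has variance at most $2$.
\end{lemma}

\begin{proof}
Write a standard normal vector as $g=\eta+\eta'$, where $\eta,\eta'$ are
independent centered normal vectors with covariances $\Gamma$ and $I_m-\Gamma$.
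We may take $\ep_i={\rm sign}(g_i)$. Then $\E(g\,|\,\ep)=a\ep$, and Jensen's
inequality gives the upper bound. Next,
$$
\E(\ep_i\,|\,\eta)=2\Phi\Big(\frac{\eta_i}{\sqrt{1-\Gamma_{ii}}}\Big)-1 .
$$
Since $|2\Phi(u)-1-au|\le|u|^3$ and
$(1-\Gamma_{ii})^{-1/2}\le1+\Gamma_{ii}$, we have
$$
|\E(\ep_i\,|\,\eta)-a\eta_i|\le3|\eta_i|^3+\Gamma_{ii}|\eta_i| .
$$
Thus $\E\,|\E(\ep\,|\,\eta)-a\eta|^2\le C\sum\Gamma_{ii}^3$. Together with
$\E f(\E(\ep\,|\,\eta))\le\E f(\ep)$, this gives the lower bound.

By the Gaussian Poincar\'e inequality, the two Gaussian variances are at most
$\pi/2$. Let $\ep^i$ be obtained from $\ep$ by changing the $i$-th sign, and let
$b$ be a subgradient of $f$ at $\ep$. Then $f(\ep)-f(\ep^i)\le2|b_i|$ and
$|b|\le1$. So, by the Efron--Stein inequality,
$$
\Var f(\ep)\le\frac12\sum_i\E\,\big(f(\ep)-f(\ep^i)\big)_+^2\le2 . \qedhere
$$
\end{proof}

\section{Construction of the noise}\label{S4}

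In this section and the next one, $S=\sum_{i=1}^n\ep_iv_i$, where the vectors
$v_i\in\R^d$ and the number $\lambda>0$ satisfy
\begin{equation}\label{frame}
\sum_iv_iv_i^T=I_d,\qquad\max_i|v_i|\le\lambda,\qquad\sum_i|v_i|^4\le\lambda^2 .
\end{equation}
Zero vectors are discarded. We single out a small part $R$ of the sum which,
when tested on convex functions, lies between two Gaussian noises. Each of
these noises is strong enough to smooth about half of the sum.

\begin{proposition}\label{noise}
There is an absolute constant $\kappa_0\ge1$ with the following property. Let
$\kappa\ge\kappa_0$ and $\kappa\lambda^2\le\frac1{40}$. Then one can split
$S=R+S'+S''$ into sums over disjoint non-random sets of indices, with covariance
matrices $\Sigma,A',A''$, and find centered normal vectors $X^\pm$ with
covariances $Q^\pm$, independent of the signs, such that
\begin{itemize}
\item[(a)] $\|\Sigma\|_\HS\le5\kappa\lambda^2$, \ $0<Q^\pm\le2\Sigma$, \
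$A'\ge\frac14I_d$, \ $A''\ge\frac13I_d$;
\item[(b)] $D(X^\pm+S')\le C\kappa^{-2}$;
\item[(c)] for every $F\in\mathcal F_\Sigma$,
$$
\E F(X^-)-1\le\E F(R)\le\E F(X^+),
$$
and $F(X^-)$, $F(R)$, $F(X^+)$ have variances at most $2$.
\end{itemize}
\end{proposition}

The splitting is obtained by random sampling, in the spirit of \cite{Ru}. To
avoid logarithms of the dimension, we work with traces of fourth powers. Note
that $\sum_j\la v_i,v_j\ra^2=|v_i|^2$. Hence, for all real $b_i$,
\begin{equation}\label{bessel}
\Big\|\sum_ib_i\,v_iv_i^T\Big\|_\HS^2=\sum_{i,j}b_ib_j\la v_i,v_j\ra^2
\le\sum_ib_i^2\,|v_i|^2 .
\end{equation}

\begin{lemma}\label{sampling}
Let $i$ run over a subset of $\{1,\dots,n\}$ in any fixed order, and let
$\chi_i$ be independent $\{0,1\}$-valued variables with means $p_i\ge|v_i|^2$.
The partial sums $M_k$ of $\sum_i(\chi_i/p_i-1)\,v_iv_i^T$ satisfy
$$
\P\Big\{\max_k\|M_k\|>\frac18\Big\}\le C\sum_i\frac{|v_i|^6}{p_i^2}.
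$$
\end{lemma}

\begin{proof}
The variables $\chi_i/p_i-1$ are centered, with second moments at most
$p_i^{-1}$ and fourth moments at most $p_i^{-3}$. Let $M$ be the full sum. In
the expansion of $\E\,\Tr(M^4)$, an ordered pair $i\ne j$ occurs in the three
patterns $iijj$, $ijji$, $ijij$. Each of the corresponding traces lies between
$0$ and $|v_i|^2|v_j|^2\la v_i,v_j\ra^2$. So, by \eqref{bessel},
$$
\E\,\Tr(M^4)\le\sum_i\frac{|v_i|^8}{p_i^3}
+3\sum_{i,j}\frac{|v_i|^2}{p_i}\,\frac{|v_j|^2}{p_j}\,\la v_i,v_j\ra^2
\le4\sum_i\frac{|v_i|^6}{p_i^2}.
$$
On symmetric matrices, $\Tr(M^4)$ is the fourth power of a norm which dominates
the operator norm. Thus $\Tr(M_k^4)$ is a submartingale, and Doob's maximal
inequality applies.
\end{proof}

\begin{proof}[{\bf Proof of Proposition} \ref{noise}]
\emph{Step 1: the partition.} Let $\mathcal T=\{2^{-k}:k\ge1\}$, and choose
$t_i\in\mathcal T$ so that
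$$
\kappa\lambda|v_i|\le t_i<2\kappa\lambda|v_i| .
$$
By \eqref{frame}, $|v_i|^2\le t_i\le\frac1{20}$ and
\begin{equation}\label{ti}
\sum_i\frac{|v_i|^6}{t_i^2}\le\frac1{\kappa^2},\qquad
\sum_{t\in\mathcal T}\ \sum_{i:\,t_i\le t}\frac{|v_i|^6}{t^2}\le\frac4{3\kappa^2}.
\end{equation}
Let $\omega_i$ be independent and uniform on $(0,1]$. The sets
$$
J=\{i:\omega_i\le t_i\},\qquad
N_t=\{i:\ t_i\le t<\omega_i\le2t\}\quad(t\in\mathcal T)
$$
form a partition of $\{1,\dots,n\}$. For $t\in\mathcal T$ and real $s\ge0$,
define
$$
\Sigma=\sum_{i\in J}v_iv_i^T,\qquad A_t=\sum_{i\in N_t}v_iv_i^T,\qquad
P_s=\sum_{i:\,t_i\le s}v_iv_i^T,\qquad
H_s=\sum_{i\in J:\,t_i>s}\frac{v_iv_i^T}{t_i}.
$$
Then $\E A_t=tP_t$ and $\E H_s=I_d-P_s$. We claim that, with positive
probability,
\begin{gather}
\|H_s-(I_d-P_s)\|\le\frac18\quad(s\ge0),\qquad
\Big\|\frac{A_t}t-P_t\Big\|\le\frac18\quad(t\in\mathcal T),\label{good1}\\
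\sum_{i\in J}\frac{|v_i|^6}{t_i^3}
+\sum_{t\in\mathcal T}\sum_{i\in N_t}\frac{|v_i|^6}{t^3}\le\frac{10}{\kappa^2},
\qquad\|\Sigma\|_\HS\le5\kappa\lambda^2 .\label{good2}
\end{gather}

For $H_s$, apply Lemma \ref{sampling} once, with $p_i=t_i$ and the indices
ordered by decreasing $t_i$. For each $A_t$, apply it with $p_i=t$ to the
indices with $t_i\le t$. By \eqref{ti}, the total probability that
\eqref{good1} fails is at most $C\kappa^{-2}$, which is less than $1/4$ if
$\kappa_0$ is large. By \eqref{ti} again, the first expression in \eqref{good2}
has mean at most $\frac73\kappa^{-2}$. By \eqref{bessel},
$$
\E\,\|\Sigma\|_\HS^2\le\sum_it_i^2|v_i|^2+\sum_it_i|v_i|^4\le6\kappa^2\lambda^4 .
$$
So each of the two inequalities in \eqref{good2} fails with probability less
than $1/4$. This proves the claim.

Fix a realization for which \eqref{good1}--\eqref{good2} hold. Let $R$, $S''$
and $S'$ be the sums of $\ep_iv_i$ over $J$, over $N_{1/2}$, and over all
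remaining indices. Since $P_{1/2}=I_d$, we have
$\frac7{16}I_d\le A''\le\frac9{16}I_d$. Also $\|\Sigma\|\le\frac18$, so that
$A'=I_d-\Sigma-A''\ge\frac14I_d$. Finally, $\|H_0-I_d\|\le\frac18$. In
particular, the vectors $v_i$, $i\in J$, span $\R^d$, and $\Sigma>0$.

\emph{Step 2: the noises.} Define the matrix
$$
\Gamma_{ij}=\frac{\la v_i,v_j\ra}{2\max\{t_i,t_j\}},\qquad i,j\in J .
$$
Since $1/\max\{t_i,t_j\}=\min\{t_i,t_j\}/(t_it_j)$, for $z\in\R^J$ we have, by
Cauchy's inequality,
$$
\la\Gamma z,z\ra
=\frac12\int_0^\infty\Big|\sum_{i\in J:\,t_i>s}\frac{z_iv_i}{t_i}\Big|^2ds
\le\frac{\|H_0\|}2\int_0^\infty\sum_{i\in J:\,t_i>s}\frac{z_i^2}{t_i}\ ds
\le|z|^2 .
$$
Hence $\Gamma$ lies between $0$ and the identity. Moreover,
$\Gamma_{ii}\le\frac12$, and $\sum\Gamma_{ii}^3\le2\kappa^{-2}$ by
\eqref{good2}.

Let $Vz=\sum_{i\in J}z_iv_i$, so that $VV^T=\Sigma$. With $a=\sqrt{2/\pi}$ and
$g$ standard normal in $\R^J$, put
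$$
X^-=aVG_\Gamma,\qquad X^+=a^{-1}Vg .
$$
If $F\in\mathcal F_\Sigma$, then $f(z)=F(Vz)$ is convex and $1$-Lipschitz,
because $\|\Sigma^{-1/2}V\|=1$. So (c) follows from Lemma \ref{domination},
if $\kappa_0$ is large. The covariance matrices of the noises are
\begin{equation}\label{Q}
Q^-=\frac2\pi\,V\Gamma V^T=\frac1\pi\int_0^\infty H_s^2\,ds,\qquad
Q^+=\frac\pi2\,\Sigma .
\end{equation}
Thus $Q^-\le\Sigma\le Q^+\le2\Sigma$. Also $Q^->0$, since $H_s=H_0$ for small
$s$. This completes the proof of (a).

\emph{Step 3: the entropy.} Let $t\in\mathcal T$. We have $H_s=H_t$ for
$t\le s<2t$, and $H_t^2\ge H_t-\frac14I_d$. Therefore, by \eqref{Q} and
\eqref{good1},
\begin{equation}\label{cover}
Q^\pm+A_t\ge\frac t\pi\Big(H_t^2+\frac{A_t}t\Big)
\ge\frac t\pi\Big(H_t+\frac{A_t}t-\frac14I_d\Big)\ge\frac t{2\pi}\,I_d .
\end{equation}
Apply Theorem \ref{T3} to $X^\pm+S'$, listing the blocks $N_t$ in the order of
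increasing $t$. An index $i\in N_t$ is preceded by the whole block $N_{t/2}$
(which may be empty). So \eqref{cover}, with $t/2$ in place of $t$, gives
$s_i\le4\pi|v_i|^2/t$. Now (b) follows from \eqref{good2}.
\end{proof}

\section{The Bernoulli case}\label{S5}

Proposition \ref{noise} bounds the relative entropy only by a small constant.
To obtain a rate, we use a self-improving argument of the kind that goes back
to Bergstr\"om \cite{Ber} (cf. also \cite{Se}, \cite{Be1}).

\begin{proposition}\label{bernoulli}
Under the conditions \eqref{frame}, $\Delta(S,Z)\le C\lambda$.
\end{proposition}

\begin{proof}
Fix $n$ and $d$. Let $K$ be the least constant such that
$\Delta(S,Z)\le K\lambda$ for all systems of at most $n$ vectors in $\R^d$ and
all $\lambda$ satisfying \eqref{frame}. Since necessarily
$\lambda\ge n^{-1/2}$, this constant is finite. We show that, for every such
system and every $\kappa\ge\kappa_0$,
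\begin{equation}\label{self}
\Delta(S,Z)\le C\,\Big(\frac K\kappa+\kappa^{3/2}\Big)\lambda,
\end{equation}
where $C$ does not depend on $\kappa$. Taking $\kappa=\max\{\kappa_0,2C\}$ then
gives $K\le2C\kappa^{3/2}$, as required. If $\kappa\lambda^2>\frac1{40}$,
\eqref{self} is trivial. Otherwise, we may use Proposition \ref{noise}.

\emph{Step 1: the smoothed sums.} Put $W^\pm=X^\pm+S'+S''$. The vectors
$(A'')^{-1/2}v_i$ which correspond to the terms of $S''$ satisfy \eqref{frame}
with $3\lambda$ in place of $\lambda$. Hence
\begin{equation}\label{half}
\Delta(S'',G_{A''})\le3K\lambda .
\end{equation}
Let $\mu_1,\mu_2$ be the laws of $X^\pm+S'$ and $S''$, and let
$\gamma_1,\gamma_2$ be the centered normal laws with the same covariances. Write
$$
\mu_1*\mu_2-\gamma_1*\gamma_2=(\mu_1-\gamma_1)*(\mu_2-\gamma_2)
+(\mu_1-\gamma_1)*\gamma_2+\gamma_1*(\mu_2-\gamma_2).
$$
By property (b) and Pinsker's inequality, $\mu_1-\gamma_1$ has total variation
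norm at most $C/\kappa$. So, by \eqref{half}, the first term is at most
$CK\lambda/\kappa$ in absolute value on every convex set. Both $\gamma_1$ and
$\gamma_2$ have covariance at least $\frac14I_d$, and
$\sum|v_i|^6\le\lambda^4$. By \eqref{bignoise}, the other two terms are
therefore at most $C\lambda^2$ in absolute value. Finally, $\gamma_1*\gamma_2$
has covariance $I_d-\Sigma+Q^\pm$. By \eqref{twogauss} and property (a), it is
within $C\kappa\lambda^2\le C\sqrt\kappa\,\lambda$ of the law of $Z$ in total
variation. Altogether,
\begin{equation}\label{smoothed}
\Delta(W^\pm,Z)\le C\,\Big(\frac K\kappa+\sqrt\kappa\Big)\lambda .
\end{equation}

\emph{Step 2: removal of the noise.} Let $B$ be a convex Borel set,
$\emptyset\ne B\ne\R^d$, and take $F\in\mathcal F_\Sigma$ from
Lemma \ref{shell}. The densities of $F(Z)$ and of all $F(x+G_{A''})$ are
bounded by $C\sqrt\kappa\,\lambda$. The preimage of an interval under $F$ is
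the difference of two nested convex sets. So, by \eqref{half}, for every $x$,
the variable $F(x+S'')$ falls into any interval of length one with probability
at most
$$
q=6K\lambda+C\sqrt\kappa\,\lambda .
$$
By independence, the same is true of $F(S)$, $F(W^-)$ and $F(W^+)$.

Now condition on $S'$ and $S''$, and apply property (c) to the function
$F(\,\cdot\,+S'+S'')$. We see that Lemma \ref{compare} applies both to
$(U,V)=(F(S),F(W^-))$ and to $(U,V)=(F(W^+),F(S))$. With $\ell=\kappa$, it gives
\begin{align*}
\P\{S\in B\}&\le\P\{F(S)\le0\}\le\P\{F(W^-)\le3\kappa\}+80q/\kappa,\\
\P\{S\in B\}&\ge\P\{F(S)\le-\kappa\}\ge\P\{F(W^+)\le-4\kappa\}-80q/\kappa .
\end{align*}
The sublevel sets of $F$ are convex, so we may replace $W^\pm$ by $Z$ at the
cost given in \eqref{smoothed}. Both $\P\{F(Z)\le3\kappa\}$ and
$\P\{F(Z)\le-4\kappa\}$ differ from $\P\{Z\in B\}$ by at most
$C\kappa^{3/2}\lambda$. This proves \eqref{self}.
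\end{proof}

\section{Proof of the upper bounds in Theorems \ref{T1}--\ref{T2}}\label{S6}

We return to a general sum $S=\xi_1+\dots+\xi_n$ of independent mean zero
random vectors, with covariance $I_d$.

\begin{theorem}\label{general}
For every $\lambda>0$,
\begin{equation}\label{main}
\Delta(S,Z)\le C\,\bigg(\lambda+
\sum_{i=1}^n\E\min\Big\{|\xi_i|^2,\ |\xi_i|^3,\ \frac{|\xi_i|^4}\lambda\Big\}\bigg).
\end{equation}
\end{theorem}

Letting $\lambda\to0$, we obtain Theorem \ref{T1}. The choice
$\lambda=\sqrt{L_4}$ gives the upper bound in Theorem \ref{T2}.

For $0<\lambda\le1$, put $\psi(x)=\min\{x^2,x^3,x^4/\lambda\}$, $x\ge0$. This
function is increasing and satisfies $\psi(2x)\le16\,\psi(x)$. It equals
$x^4/\lambda$ for $x\le\lambda$, and $x^2\min\{1,x\}$ for $x\ge\lambda$.

We first treat sums which are smoothed by a noise of constant size. The
cancellation of the third order terms by symmetry in the next proof follows
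Fang and Koike \cite{F-K}.

\begin{lemma}\label{smooth}
Let $Y=\sum\zeta_i$ be a finite sum of independent mean zero random vectors,
with covariance matrix $V$. If $\sum\E\,\psi(|\zeta_i|)\le2\lambda$ and
$Q\ge\frac14I_d$, then
$$
\TV(Y+G_Q,\,G_{V+Q})\le C\lambda .
$$
\end{lemma}

\begin{proof}
Given a Borel set $B$, let $f(x)=\P\{x+G_Q\in B\}$. One can write
$f(x)=\E f_0(x+\frac12Z)$ with $0\le f_0\le1$. Differentiating the Gaussian
density, we see that all derivatives of $f$ of order at most $4$ along unit
vectors are bounded by $C$. Also, for any symmetric matrix $A$,
$$
|\la f''(x),A\ra|=4\,\big|\E f_0(x+\tfrac12Z)\,(\la AZ,Z\ra-\Tr A)\big|
\le C\,\|A\|_\HS,
$$
so that $\|f''(x)\|_\HS\le C$.

Put $\varphi(\theta)=\E f(\theta Y+\sqrt{1-\theta^2}\,G_V)$. It suffices to
show that $|\varphi'(\theta)|\le C\lambda$ for $0<\theta<1$. Gaussian
integration by parts gives
$$
\varphi'(\theta)=\E\,\la Y,u(Y)\ra-\la V,\E\,u'(Y)\ra,\qquad
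u(x)=\E\,\nabla f\big(\theta x+\sqrt{1-\theta^2}\,G_V\big).
$$
Here $\|u'(x)\|_\HS\le C$ and $\|u'(x)-u'(y)\|\le C\min\{1,|x-y|\}$.

Let $\zeta_i',\zeta_i''$ be independent copies of $\zeta_i$, and put
$$
\delta_i=\zeta_i'-\zeta_i,\qquad
m_i=2\max\{|\zeta_i|,|\zeta_i'|,|\zeta_i''|\},\qquad
q_i(s)=\la u'(Y+s\delta_i)\,\delta_i,\delta_i\ra .
$$
Then $|\delta_i|\le m_i$ and $\sum\E\,\psi(m_i)\le C\lambda$. Exchanging
$\zeta_i$ and $\zeta_i'$, we get
$2\,\E\,\la\zeta_i,u(Y)\ra=\E\,\la\delta_i,u(Y+\delta_i)-u(Y)\ra$. Hence
\begin{equation}\label{stein}
2\varphi'(\theta)=\sum_i\bigg[\E\int_0^1q_i(s)\,ds
-\big\la\E\,\delta_i\delta_i^T,\ \E\,u'(Y)\big\ra\bigg].
\end{equation}
We split $q_i(s)$ and $\delta_i\delta_i^T$ according to the event
$E_i=\{|\delta_i|\le\lambda\}$ and its complement.

On $E_i$, the trapezoid rule replaces $\int_0^1q_i$ by
$\frac12(q_i(0)+q_i(1))$, with error at most $C|\delta_i|^4$. The exchange of
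$\zeta_i$ and $\zeta_i'$ preserves $E_i$ and swaps $q_i(0)$ with $q_i(1)$. So,
up to an error $C\sum\E\,|\delta_i|^41_{E_i}$, this part of \eqref{stein} equals
$$
\E\,\la M-\E M,\,u'(Y)\ra,\qquad M=\sum_i\delta_i\delta_i^T\,1_{E_i}.
$$
By independence,
$$
\E\,\|M-\E M\|_\HS^2\le\sum_i\E\,|\delta_i|^41_{E_i}
\le\lambda\sum_i\E\,\psi(m_i)\le C\lambda^2 .
$$
Hence this part is at most $C\lambda$ in absolute value.

In the complementary part, replace the argument of $u'$ in both terms by
$Y-\zeta_i$. Since this vector is independent of $\delta_i$, the two terms then
cancel. The error in the $i$-th summand is at most
$$
C\,\E\,|\delta_i|^21_{E_i^c}\min\{1,m_i\}
+C\,\E\,|\delta_i|^21_{E_i^c}\cdot\E\min\{1,|\zeta_i''|\}
\le C\,\E\,\psi(m_i),
$$
because $\zeta_i''$ is independent of $\delta_i$, and $m_i>\lambda$ on $E_i^c$.
These errors sum to at most $C\lambda$.
\end{proof}

To pass from Bernoulli sums to general ones, we extract a Bernoulli part from
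each summand. This is a classical device (see \cite{G-K} for its use in the
entropic CLT).

\begin{proof}[{\bf Proof of Theorem} \ref{general}]
The sum in \eqref{main} does not increase with $\lambda$. Replacing $\lambda$
by the whole expression in the brackets, we may therefore assume that this sum
is at most $\lambda$. We then have to show that $\Delta(S,Z)\le C\lambda$, and
we may also assume that $\lambda\le\frac18$.

Let $\xi_i'$ be independent copies of $\xi_i$, and define
$$
w_i=\frac{\xi_i-\xi_i'}2,\qquad v_i=w_i\,1_{\{|w_i|\le8\lambda\}},\qquad
\zeta_i=\xi_i-v_i .
$$
Take signs $\ep_i$ independent of all these vectors. The vector
$\zeta_i+\ep_iv_i$ equals $\xi_i'$ if $\ep_i=-1$ and $|w_i|\le8\lambda$, and it
equals $\xi_i$ otherwise. By symmetry, it has the same law as $\xi_i$. Thus $S$
has the same law as $Y+\sum\ep_iv_i$, where $Y=\sum\zeta_i$. In particular,
$\E\,\zeta_i=0$, and the covariance of $Y$ is $I_d-Q$, where
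$$
Q=\E A,\qquad A=\sum_iv_iv_i^T .
$$

Both $|w_i|$ and $|\zeta_i|$ are at most $\max\{|\xi_i|,|\xi_i'|\}$. Hence
$\sum\E\,\psi(|w_i|)\le2\lambda$ and $\sum\E\,\psi(|\zeta_i|)\le2\lambda$.
We have $\psi(x)\ge8\lambda x^2$ for $x>8\lambda$, and
$\psi(x)\ge x^4/(8\lambda)$ for $x\le8\lambda$. It follows that
$$
\sum_i\E\,|w_i|^2\,1_{\{|w_i|>8\lambda\}}\le\frac14,\qquad
\E\,\|A-Q\|_\HS^2\le\sum_i\E\,|v_i|^4\le16\lambda^2 .
$$
Since $\sum\E\,w_iw_i^T=\frac12I_d$, the first inequality gives
$Q\ge\frac14I_d$. By the second one, $A\ge\frac18I_d$ outside an event of
probability at most $C\lambda^2$.

Condition on all $\xi_i,\xi_i'$, so that $Y$ and the $v_i$ are fixed. If
$A\ge\frac18I_d$, Proposition \ref{bernoulli} applies to the vectors
$A^{-1/2}v_i$. Together with \eqref{twogauss}, it gives, conditionally,
$$
\Delta\Big(Y+\sum_i\ep_iv_i,\ Y+G_Q\Big)\le
C\lambda+C\,\Big(\sum_i|v_i|^4\Big)^{1/2}+C\,\|A-Q\|_\HS .
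$$
On the exceptional event, we bound this distance by $1$. Taking expectations,
we get $\Delta(S,Y+G_Q)\le C\lambda$. Finally, $\TV(Y+G_Q,Z)\le C\lambda$ by Lemma \ref{smooth}.
\end{proof}

\begin{remark}
Theorem \ref{general} also gives $\Delta(S,Z)\le CL_s$ for $2<s\le3$, and
$\Delta(S,Z)\le CL_s^{1/(s-2)}$ for $3\le s\le4$. For the latter, use
$\min\{x^3,x^4/\lambda\}\le\lambda^{3-s}x^s$. With second moments only, we get
$$
\Delta(S,Z)\le C\,\Big(\sum_i\E\min\{|\xi_i|^2,|\xi_i|^4\}\Big)^{1/2}.
$$
This is a form of Lindeberg's theorem in which the dimension may grow
arbitrarily with $n$.
\end{remark}

\section{Lower bounds}\label{S7}

For $\delta>0$, let $Y_\delta=\delta(N-\delta^{-2})$, where $N$ is a Poisson
variable with mean $\delta^{-2}$. Then
$$
\E Y_\delta=0,\qquad\E Y_\delta^2=1,\qquad\E Y_\delta^3=\delta,\qquad
\E Y_\delta^4=3+\delta^2 .
$$
The normalized sum of $n$ independent copies of $Y_\delta$ has the law of
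$Y_{\delta/\sqrt n}$. Since $\P\{|Y_\delta|\le2\}\ge\frac34$, the variable
$Y_\delta$ has an atom of mass at least $c\min\{1,\delta\}$. Hyperplanes are
convex sets of Gaussian measure zero. So, if one of the coordinates of $Z_n$
has the law of $Y_\delta$, then
\begin{equation}\label{atom}
\Delta(Z_n,Z)\ge c\min\{1,\delta\}.
\end{equation}

\begin{proof}[{\bf Proof of the lower bound in Theorem} \ref{T2}]
Let the coordinates of $X_1$ be independent copies of $Y_{\sqrt d}$. Then $X_1$
is isotropic, and $\E\,|X_1|^4=2d^2+2d\le4d^2$. The coordinates of $Z_n$ are
independent copies of $Y_\delta$ with $\delta=\sqrt{d/n}$, and \eqref{lower}
reads $\Delta(Z_n,Z)\ge c\min\{1,\delta\sqrt d\}$.

Put $k=\min\{d,\lfloor\delta^{-2}\rfloor\}$. If $k$ is bounded by an absolute
constant, the assertion follows from \eqref{atom}. So we may assume that $k$ is
large. Then $\delta\sqrt k\le1$, and it suffices to prove that
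$\Delta(Z_n,Z)\ge c\,\delta\sqrt k$.

The polynomial $p(x)=x^4+x^3+x^2-4$ is convex. It satisfies
$\E\,p(Y_\delta)=\delta+\delta^2$, and $\E\,p(g)=0$ for a standard normal $g$.
Let
$$
f(x)=\Phi\Big(\frac{p(x_1)+\dots+p(x_k)}{\sqrt k}\Big),\qquad x\in\R^d .
$$
The function $1-f$ is a mixture of indicators of convex sets, so
$\E f(Z_n)-\E f(Z)\le\Delta(Z_n,Z)$.

Replace the first $k$ coordinates of $Z$ by those of $Z_n$, one at a time. At
each step, let $w$ be the contribution of the other $k-1$ coordinates to the
argument of $\Phi$. Then $|\E\,w|\le2$ and $\Var(w)\le C$, so that
$\E\,\Phi'(w)\ge c$. By Taylor's formula,
$$
\Phi\Big(w+\frac{p(x)}{\sqrt k}\Big)
=\Phi(w)+\Phi'(w)\,\frac{p(x)}{\sqrt k}+\frac{r_w(x)}k,
$$
where
$$
r_w(x)=p(x)^2\int_0^1(1-s)\,\Phi''\Big(w+\frac{s\,p(x)}{\sqrt k}\Big)\,ds .
$$
We have $|r_w'''(x)|\le C(1+|x|^{17})$, uniformly in $w$ and $k$.

Both $Y_\delta$ and $g$ are sums of $\lceil\delta^{-2}\rceil$ i.i.d. centered
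terms, with the same variance, whose absolute moments of any fixed order $j$
are $O(\delta^j)$. All mixed partial sums of these terms have bounded moments
of every fixed order. So, by Lindeberg's replacement argument, each term costs
at most $C\delta^3$, and $|\E\,r_w(Y_\delta)-\E\,r_w(g)|\le C\delta$ for every
fixed $w$.

Thus each of the $k$ steps increases the expectation of $f$ by at least
$c\delta/\sqrt k-C\delta/k$, which exceeds $c\delta/(2\sqrt k)$ for large $k$.
Summing over the steps completes the proof.
\end{proof}

\begin{remark}\label{R-third}
Given $\beta\ge d^{3/2}$, let $X_1$ have independent coordinates, the first one
distributed as $Y_\beta$ and the others standard normal. Since
$\E\,|Y_\beta|^3\le(3+\beta^2)^{1/2}$, we have $\E\,|X_1|^3\le C\beta$, while
$\Delta(Z_n,Z)\ge c\min\{1,\beta/\sqrt n\}$ by \eqref{atom}. So
Theorem \ref{T1} is sharp up to an absolute constant, in every dimension and
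for every possible order of the third moment.
\end{remark}

\end{document}
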